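\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{bij}{Bijection}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\D}{\mathsf{D}}

\title{Cut-and-slide bijections for maps of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Goulden--Jackson recurrence for triangulations and the Carrell--Chapuy recurrence for general maps by explicit bijections, in every genus and for any number of faces. Complete bijective proofs were previously available only for one-faced maps and for planar maps. Our second bijection has a refinement that controls all face degrees, from which the first two equations of the KP hierarchy for maps follow. The bijections also give a polynomial-time uniform sampler for triangulations of prescribed size and genus.
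\end{abstract}

\section{Introduction}

\textbf{Context.}
A map is a graph drawn on a closed oriented surface, which it cuts into disks. Deleting the root edge \cite{Tutte,WL} allows one to count maps of any genus, at the price of recording the degrees of many faces at once. Much simpler recurrences come from the KP hierarchy, a family of partial differential equations satisfied by generating functions of maps \cite{KKN,GJ}.

Let $T(n,g)$ count rooted cubic maps, or dually triangulations, with $3n$ edges and genus $g$, with the convention $T(0,g)=\mathbf 1_{g=0}$. Goulden and Jackson \cite{GJ} showed that, for $n\geq1$,
\begin{equation}\label{GJ}
\begin{split}
(n+1)T(n,g)={}&4n(3n-2)(3n-4)T(n-2,g-1)+4(3n-1)T(n-1,g)\\
&+4\sum_{\substack{i+j=n-2\\ g_1+g_2=g}}(3i+2)(3j+2)T(i,g_1)T(j,g_2)+2\cdot\mathbf 1_{n=g=1}.
\end{split}
\end{equation}
Let $Q_g(n,f)$ count all rooted maps with $n$ edges, $f$ faces and genus $g$. Carrell and Chapuy \cite{CC} showed that, for $n\geq 1$,
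\begin{equation}\label{CC}
\begin{split}
(n+1)Q_g(n,f)={}&2(2n-1)\big(Q_g(n-1,f)+Q_g(n-1,f-1)\big)\\
&+(2n-3)(n-1)(2n-1)Q_{g-1}(n-2,f)\\
&+3\sum_{\substack{i+j=n-2\\ f_1+f_2=f\\ g_1+g_2=g}}(2i+1)(2j+1)Q_{g_1}(i,f_1)Q_{g_2}(j,f_2).
\end{split}
\end{equation}

The problem of explaining these formulas by bijections has been solved in two cases. For one-faced maps, where \eqref{CC} is the Harer--Zagier recurrence \cite{HZ}, this is the work of Chapuy \cite{Chapuy} and of Chapuy, F\'eray and Fusy \cite{CFF}. For planar maps it is the work of Louf \cite{Louf}, who also sketched a proof of \eqref{GJ} for two faces and asked for the general case. Schabanel \cite{Schabanel} has since treated the planar case of a related formula \cite{LoufToda}, and records the general problem as open.

\textbf{Contributions of this article.}
We give bijective proofs of \eqref{GJ} and \eqref{CC} with no restriction on the genus or on the number of faces (Theorems \ref{thm:precubic} and \ref{thm:CC}). The bijections run in polynomial time and do not use the involution principle. The second one proves \eqref{CC} multiplied by $2$.

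The formulas in the two main theorems of \cite{Louf} all extend to any genus. For the precubic formula and the generalized R\'emy formula the extension is bijective (Theorems \ref{thm:precubic} and \ref{thm:remy}). For the cut-and-slide formula on general maps it follows from our bijections by a short calculation (Corollary \ref{cor:cs}). Finally, we refine \eqref{CC} by controlling the degrees of all faces (Theorem \ref{thm:deg}), and deduce the first two KP equations for maps.

\textbf{Comments and related works.}
The idea of sliding along a depth-first path until an obstruction is met comes from \cite{Louf}, as does the use of precubic maps. Earlier sliding bijections are due to Bettinelli \cite{Bettinelli}. Louf explores the dual map, and suggests that a general map should have $2g+f-1$ special half-edges. We explore the map itself, and the special edges are then simply the back edges of the search. The slide changes the way edges are attached, but preserves the number of attachment points in each face, and this is why it works in any genus. We do not claim that our bijections restrict to those of \cite{Chapuy,CFF,Louf}.

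The root decompositions we start from are classical \cite{Tutte,WL,AB}. For trivalent maps they also underlie the correspondence with linear lambda terms \cite{BGJ,Zeilberger}. With our bookkeeping they are combinatorial forms of the Schwinger--Dyson equation of a matrix model in an external field \cite{MS,GN}, which inspired the notation. Iterated root deletion was recently used in \cite{BGM} to interpret the topological recursion, a different family of identities. Recurrences with degree control for bipartite maps have been obtained from integrable hierarchies in \cite{LoufToda,Bonzom}. Our formulas are of the kind that these hierarchies produce, and we claim novelty for the proofs rather than for the identities. We do not treat the rest of the KP hierarchy, nor the formulas of \cite{KZ,LoufToda}.

\textbf{Structure of the paper.}
Section \ref{sec:def} states the main results. Section \ref{sec:bij} constructs the bijections from four lemmas, which are proved in Section \ref{sec:proofs}. Section \ref{sec:deg} deals with degrees and the KP equations, Section \ref{sec:calc} proves Corollary \ref{cor:cs}, and Section \ref{sec:sample} is about random generation.

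\section{Definitions and main results}\label{sec:def}

\begin{definition}
A \textbf{map} is a connected graph, with loops and multiple edges allowed, together with a cyclic order of the half-edges at each vertex. If it has $v$ vertices, $n$ edges and $f$ faces, its \textbf{genus} $g$ is given by $v-n+f=2-2g$. All maps are \textbf{rooted}: a root is inserted in a corner and cuts it in two, so that there are $2n+1$ corners.

A \textbf{pin} is a dangling half-edge inserted in a corner, which it also cuts in two. Pins are indistinguishable and do not count as edges, so there are $\binom{2n+k}{k}$ ways to add $k$ pins to a map.

A \textbf{precubic map} has all its degrees equal to $1$ or $3$, and its root vertex has degree $1$. Its other vertices of degree $1$ are its \textbf{leaves}.
\end{definition}

The exploration of Section \ref{sec:explo} selects $2g+f-1$ edges in a precubic map, called its \emph{back edges}.

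\begin{thm}\label{thm:precubic}
Precubic maps of genus $g$ with a marked back edge are in bijection with the disjoint union of
\begin{itemize}
\item precubic maps of genus $g-1$ with a set of three marked leaves;
\item ordered pairs of precubic maps of total genus $g$, each with a marked leaf.
\end{itemize}
The total numbers of edges, faces and unmarked leaves are preserved. Hence
\begin{equation}\label{precubic}
(2g+f-1)\,\alpha^{(0)}_g(n,f)=\alpha^{(3)}_{g-1}(n,f)+\sum_{\substack{i+j=n\\ f_1+f_2=f\\ g_1+g_2=g}}\alpha^{(1)}_{g_1}(i,f_1)\,\alpha^{(1)}_{g_2}(j,f_2),
\end{equation}
where $\alpha^{(k)}_g(n,f)$ counts precubic maps of genus $g$ with $n$ edges, $f$ faces and a set of $k$ marked leaves.
\end{thm}

\begin{cor}\label{cor:GJ}
The Goulden--Jackson formula \eqref{GJ} is the case of Theorem \ref{thm:precubic} with no unmarked leaves.
\end{cor}

\begin{thm}\label{thm:CC}
Let $n\geq1$. Maps of genus $g$ with $n$ edges, $f$ faces and at most one marked corner are in bijection with the disjoint union of
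\begin{itemize}
\item four copies of the maps of genus $g$ with $n-1$ edges, $f$ faces and one pin;
\item four copies of the maps of genus $g$ with $n-1$ edges, $f-1$ faces and one pin;
\item six copies of the maps of genus $g-1$ with $n-2$ edges, $f$ faces and three pins;
\item six copies of the ordered pairs of maps with one pin each, having in total genus $g$, $n-2$ edges and $f$ faces.
\end{itemize}
Counting both sides gives twice the Carrell--Chapuy formula \eqref{CC}.
\end{thm}

Call a map \emph{pointed} if a non-empty set of its vertices is marked.

\begin{thm}[R\'emy bijection in any genus]\label{thm:remy}
Pointed maps with at least one edge are in bijection with the disjoint union of two copies of the unpointed maps with one pin, the pointed maps with one pin, and the ordered pairs of pointed maps. The total number of edges drops by one, and the total numbers of faces and of unmarked vertices are preserved.
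\end{thm}

Start from a planar map with one marked vertex. By Euler's formula, its image is then either a planar unpointed map or a pair of planar maps with one marked vertex each. This gives the formula of \cite[Theorem 2]{Louf}, and for trees the formula of R\'emy \cite{Remy}.

Combining the last two theorems yields the following identity.

\begin{cor}\label{cor:cs}
Put $v=n+2-2g-f$ and $v_1=i+2-2g_1-f_1$. If $v\geq1$, then
\begin{equation}\label{cs}
\begin{split}
(2g+f-1)Q_g(n,f)={}&\sum_{k\geq1}\binom{v+2k}{2k+1}Q_{g-k}(n,f)\\
&+\sum_{\substack{i+j=n-1\\ f_1+f_2=f\\ g_1+g_2+k=g,\ k\geq 0}}\binom{v_1}{2k+1}Q_{g_1}(i,f_1)\,(2j+1)Q_{g_2}(j,f_2).
\end{split}
\end{equation}
\end{cor}

For $f=1$ this is Chapuy's identity \cite{Chapuy}, and for $g=0$ it is the cut-and-slide formula of \cite[Theorem 1]{Louf}.

\section{The bijections}\label{sec:bij}

When we take a map apart, each piece has attachment points for the edges that were cut earlier. To count the faces after reattaching these edges, one only needs to know how the attachment points are arranged along the faces of the piece. We first introduce a language for bijections that respect this arrangement.

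\subsection{Objects with a boundary}

\begin{definition}
A \textbf{class} is a set of objects, each having a \textbf{weight}, which is a monomial in $t$ and $x$, and a \textbf{boundary}. A boundary is a finite set of \textbf{slots}, distributed among one linearly ordered list, the \textbf{root word}, and finitely many cyclically ordered lists, the \textbf{cycles}. Any of these lists may be empty.

An \textbf{equivalence} $A\simeq B$ is a weight-preserving bijection $a\mapsto b$ together with, for each $a$, a bijection between the slots of $a$ and $b$ that carries the boundary of $a$ to that of $b$. In particular $a$ and $b$ must have the same number of cycles, empty ones included.
\end{definition}

The class $1$ has one object, of weight $1$, with an empty root word and no cycle. The class $J$ is the same, except that the root word has one slot. We write $y$ instead of $J$ when slots stand for corners. Multiplying a class by $t$ or $x$ multiplies its weights. We use the following operations.
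\begin{itemize}
\item $A+B$ is the disjoint union, and $2A=A+A$.
\item $AB$ consists of pairs. Weights are multiplied, root words are concatenated, and all cycles are kept.
\item $\tr A$ has the objects of $A$, with the root word closed up into a new cycle. Its root words are empty. We put $N=\tr 1$.
\item $A^\bullet$ consists of the pairs $(a,s)$, where $s$ is a slot of $a$, with the boundary of $a$. The class $A^-$ consists of the same pairs, with $s$ deleted from the boundary.
\item If all root words of $A$ are non-empty, $\nu A$ is $A$ with the last slot of the root word deleted. Thus $A\simeq(\nu A)y$.
\item $\nabla A$ also consists of the pairs $(a,s)$. If the root word of $a$ is $UsV$, the new root word is $U$, and $(V)$ is a new cycle. If the root word is $U$ and $s$ lies in a cycle $(sV)$, this cycle disappears and the new root word is $UV$.
\item $\D A$ is defined like $\nabla A$, after first replacing $s$ by $s'ss''$. In the first case we get the root word $Us'$ and the cycle $(s''V)$. In the second case we get the root word $Us''Vs'$.
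\end{itemize}
The last two operations describe what happens to the faces when an edge is drawn from the root to $s$. All the operations distribute over $+$. They also respect equivalences, because a chosen slot can be transported by the bijection between slots.

\begin{lem}\label{lem:rules}
For all classes $A$ and $B$ there are equivalences
\begin{gather}
AB\simeq BA,\tag{R1}\label{R1}\\
\nabla(JA)\simeq J\nabla A+\tr A,\qquad \D(yA)\simeq y\D A+y\tr(yA),\tag{R2}\label{R2}\\
\nabla(A\tr B)\simeq(\nabla A)\tr B+A\,\nabla\tr B,\quad\text{and likewise for }\D,\tag{R3}\label{R3}\\
\nabla(A^\bullet)\simeq(\nabla A)^\bullet+\nabla A,\qquad(\D A)^\bullet\simeq\D(A^\bullet)+\D A,\tag{R4}\label{R4}
\end{gather}
and, if all root words of $A$ are non-empty,
\begin{equation}
(\D A)^-\simeq\D(A^-+\nu A)+\nu\D A+NA.\tag{R5}\label{R5}
\end{equation}
\end{lem}

The equivalence \eqref{R1} exchanges the two factors and matches the two root words position by position. It therefore moves the edges attached there, and all the sliding comes from it. We use it freely from now on.

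\begin{lem}\label{lem:unfold}
Fix classes $B$ and $C$. Define $KA=tC(BA+\nabla A)$, or the same with $\D$ in place of $\nabla$, and put $PA=\sum_{k\geq0}K^kA$. Then $PA\simeq A+KPA$. Moreover, every equivalence $Y\simeq A+KY$ determines an equivalence $Y\simeq PA$.
\end{lem}

An object of $PA$ should be pictured as a path, with one step for each application of $K$, at the bottom of which hangs an object of $A$.

\subsection{The exploration}\label{sec:explo}

\begin{definition}
An \textbf{open map} is a precubic map in which some leaves have been turned into \textbf{legs}; these no longer count as leaves. Its slots are its legs. The root word lists the legs met on a tour of the root face, starting from the root, and every other face gives a cycle in the same way. The weight has a factor $t$ per trivalent vertex and a factor $x$ per unmarked leaf.

Let $m^{(k)}$ be the class of open maps with a set of $k$ marked leaves. We put $m=m^{(0)}$, $\xi=m^{(1)}$ and $\phi=\tr\xi$.
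\end{definition}

The \textbf{exploration} of an open map is the following recursive procedure. If the map is a single edge, stop. Otherwise the root vertex is adjacent to a trivalent vertex $u$. Delete the root vertex and its edge, and split $u$ into two vertices $u_1,u_2$ of degree $1$, where $u_1$ carries the half-edge by which the tour of the root face first leaves $u$.
\begin{itemize}
\item If this disconnects the map, root the two components at $u_1$ and $u_2$, and explore them in this order.
\item If not, call the edge ending at $u_2$ a \textbf{back edge}, turn $u_2$ into a leg, root the map at $u_1$, and explore it.
\end{itemize}
This is a depth-first search. Until the end of Section \ref{sec:cs}, we apply Lemma \ref{lem:unfold} with
\[KA=t(2mA+\nabla A).\]
The two copies of $mA$ record whether $A$ is the first or the second component.

\begin{lem}\label{lem:cubic}
An open map of genus $g$ with $f$ faces has $2g+f-1$ back edges. Moreover,
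\begin{gather*}
m\simeq x+J+t(m^2+\nabla m),\qquad \xi\simeq1+K\xi,\\
m^{(3)}\simeq2t\,\xi\, m^{(2)}+Km^{(3)},\qquad\nabla\phi\simeq2m^{(2)}.
\end{gather*}
The first three equivalences are given by the first step of the exploration.
\end{lem}

\subsection{Cut-and-slide bijection}\label{sec:cs}

The bijection of Theorem \ref{thm:precubic} has three stages. Let $\dot m$ be the class of open maps with a marked back edge.

\begin{bij}[Cut]\label{bij:cut}
$\dot m+m^\bullet\simeq PJ$.
\end{bij}
\begin{proof}
A marked back edge is either found at the first step of the exploration or belongs to one of the resulting pieces. Treating a marked leg in the same way, we get
\[\dot m\simeq t(2m\dot m+\nabla\dot m+\nabla m),\qquad m^\bullet\simeq J+t\big(2m\,m^\bullet+(\nabla m)^\bullet\big).\]
By \eqref{R4}, the sum $Y=\dot m+m^\bullet$ satisfies $Y\simeq J+KY$. Apply Lemma \ref{lem:unfold}.
\end{proof}

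In words, we follow the exploration from the root down to the leg that was created by cutting the marked edge.

\begin{bij}[Slide]\label{bij:slide}
$PJ\simeq J\xi+tP\phi$.
\end{bij}
\begin{proof}
By \eqref{R1} and \eqref{R2}, $K(J\xi)\simeq JK\xi+t\phi$. Hence $Y=J\xi+tP\phi$ satisfies
\[J+KY\simeq J(1+K\xi)+t(\phi+KP\phi)\simeq Y,\]
and Lemma \ref{lem:unfold} applies.
\end{proof}

In words, we replace the leg at the bottom of the path by a marked leaf, and keep a spare slot at the front of the root word. We then climb the path. Whenever a side branch puts slots in front of the spare one, the attachments are shifted by one position, which brings the spare slot back to the front. We stop at the first vertex whose back edge is attached to the spare slot, and delete this vertex. The piece below it has a root and a marked leaf, and becomes the object of $\phi$. Its legs may still be attached to the upper part of the path. The third stage deals with this, and it is where a handle can be removed.

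\begin{bij}[Exchange]\label{bij:exch}
$P\phi\simeq\xi\phi+m^{(3)}$.
\end{bij}
\begin{proof}
By \eqref{R3} and Lemma \ref{lem:cubic}, $K(\xi\phi)\simeq(K\xi)\phi+2t\,\xi\, m^{(2)}$. Hence $Y=\xi\phi+m^{(3)}$ satisfies
\[\phi+KY\simeq(1+K\xi)\phi+\big(2t\,\xi\, m^{(2)}+Km^{(3)}\big)\simeq Y,\]
and Lemma \ref{lem:unfold} applies.
\end{proof}

In words, we end the path with a marked leaf and climb again. If no back edge is attached to the object of $\phi$, we obtain two separate maps. Otherwise, at the first vertex where this happens, the object of $\phi$ is viewed as a branch with two marked leaves, its former root being one of them. The order of these two leaves decides on which side of the path the branch is placed.

\begin{proof}[Proof of Theorem \ref{thm:precubic}]
The three stages give
\[\dot m+m^\bullet\simeq J\xi+t\big(\xi\phi+m^{(3)}\big).\]
Restrict this equivalence to the objects without slots. There are none in $m^\bullet$ or in $J\xi$, so we obtain a bijection between the sets in the theorem. It removes one trivalent vertex and preserves the number of unmarked leaves.

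It also preserves the total number of faces, because a map with $f$ faces has $f-1$ cycles, and a pair in $\xi\phi$ has $f_1+f_2-1$ cycles. Three vertices of degree $1$ are created, namely three marked leaves, or two marked leaves and a root. Thus the number of edges is unchanged and the number of vertices grows by $2$. Euler's formula gives the genera.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GJ}]
Erase the root vertex and its edge, and smooth out the resulting vertex of degree $2$. This identifies leafless precubic maps with $3n+2$ edges and rooted cubic maps with $3n$ edges; for $n=0$ there is one such precubic map. These maps have $n+1$ back edges, which accounts for the left side of \eqref{GJ}.

A precubic map that is not a tree is built from a unique leafless one by grafting its leaves, in any prescribed order, on sides of edges. Each grafting adds two edges. So the maps with three leaves, $3n+2$ edges and genus $g-1$ are counted by
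\[\tfrac16\cdot2(3n-4)\cdot2(3n-2)\cdot2(3n)\,T(n-2,g-1)+2\cdot\mathbf 1_{n=g=1},\]
where the last term counts the two trees with three leaves. The maps with one leaf are the single edge and, for each $i$ and $g_1$, the $2(3i+2)T(i,g_1)$ maps of genus $g_1$ with $3i+4$ edges. Pairs containing the single edge contribute $4(3n-1)T(n-1,g)$, and the other pairs contribute the quadratic term.
\end{proof}

\subsection{General maps}\label{sec:general}

We now take the corners as slots. Let $w^{(k)}$ be the class of maps with $k$ pins, with a factor $t$ per edge and $x$ per vertex. The root word lists the corners of the root face, starting from the root, and every other face gives a cycle. For the rest of the paper we put
\begin{gather*}
w=w^{(0)},\qquad\xi=w^{(1)},\qquad\phi=\tr\xi,\qquad\rho=1+2t\xi,\\
SA=t(2wA+\D A),\qquad KA=ySA,
\end{gather*}
and $P$ refers to this new $K$. Rule \eqref{R2} gives
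\begin{equation}\label{star}
S(yA)\simeq KA+ty\tr(yA).
\end{equation}

\begin{lem}\label{lem:general}
There are equivalences
\begin{gather*}
w\simeq y(x+tw^2+t\D w),\qquad\xi\simeq yw+K\xi,\\
w^{(3)}\simeq y\rho\, w^{(2)}+Kw^{(3)},\qquad\D\phi\simeq2w^{(2)}.
\end{gather*}
\end{lem}

Since $K1\simeq2tyw$, it follows that $\rho\simeq1+K\rho$. Lemma \ref{lem:unfold} then gives $P(yw)\simeq\xi$ and $P1\simeq\rho$.

The class $W=w^-+\nu w$ has $2n+2$ objects for each map with $n$ edges. We identify it with the set of maps with at most one marked corner. Again there are three stages.

\begin{bij}[Corner deletion]\label{bij:del}
$W\simeq2x\rho+tN\xi+3tP\D w$.
\end{bij}
\begin{proof}
By Lemma \ref{lem:general},
\[\nu w\simeq x+tw^2+t\D w,\qquad w^-\simeq\nu w+ty\big(2ww^-+(\D w)^-\big).\]
Adding these and using \eqref{R5},
\[W\simeq2x+2tw^2+2t\D w+ty\big(2ww^-+\D W+\nu\D w+Nw\big).\]
Now $w^2\simeq yw\,\nu w$ and $y\,\nu\D w\simeq\D w$. Therefore
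\[W\simeq2x+tNyw+3t\D w+KW.\]
Apply Lemma \ref{lem:unfold}, noting that the slotless factors $x$ and $N$ commute with $P$.
\end{proof}

We write $A\approx B$ for a bijection that preserves the weight and the number of cycles, but possibly not the rest of the boundary.

\begin{bij}[Cut and slide]\label{bij:cs2}
$P\D w\approx P\phi$.
\end{bij}
\begin{proof}
We return to legs. To \emph{fill} a class is to replace each slot of each object by a run of consecutive slots of arbitrary length, possibly zero. For maps, this means inserting legs in the corners. The slotless objects of a filled class are just the original objects, with the same weights and numbers of cycles.

Filling commutes with sums, products and $\tr$, and turns $y$ into $\sum_{k\ge0}J^k$. It turns $\D$ into $\nabla$, because choosing one slot in a run amounts to choosing the two runs on either side of it. In this proof only, $y,w,\xi,\phi$ denote the filled classes, $S,K,P$ are defined with $\nabla$, and $w^\bullet$ is the class of filled maps with a marked leg. Lemma \ref{lem:general} remains valid with $\nabla$ in place of $\D$. So does \eqref{star}, for every class $A$, since iterating \eqref{R2} gives
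\[\nabla(J^kA)\simeq J^k\nabla A+\sum_{i+j=k-1}J^i\tr(J^jA).\]

As $y^\bullet\simeq yJy$, Lemma \ref{lem:general} gives $w^\bullet\simeq yA_1$ and $J\xi\simeq yA_2$, where
\[A_1=Jw+t\big(2ww^\bullet+(\nabla w)^\bullet\big),\qquad A_2=Jw+JS\xi.\]
We use \eqref{R4} in the first line below, \eqref{R2} in the second, and then \eqref{star} in both:
\begin{align*}
A_1+t\nabla w&\simeq Jw+S(w^\bullet)\simeq Jw+ty\tr(w^\bullet)+KA_1,\\
A_2+t\phi&\simeq Jw+S(J\xi)\simeq Jw+ty\tr(J\xi)+KA_2.
\end{align*}
Moreover $\tr(w^\bullet)\simeq\tr(J\xi)$. Indeed, turn the root into a pin and the marked leg into the new root; the factor $J$ stands for the slot of that leg.

Put $E=Jw+ty\tr(w^\bullet)$. Both $Y=A_1+tP\nabla w$ and $Y=A_2+tP\phi$ satisfy $Y\simeq E+KY$. By Lemma \ref{lem:unfold} they are equivalent. Every object of $A_1$ or $A_2$ has a slot, so restricting to slotless objects gives the result.
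\end{proof}

\begin{bij}[Exchange]\label{bij:exch2}
$P\phi\simeq\rho\phi+2tw^{(3)}$.
\end{bij}
\begin{proof}
By \eqref{R3} and Lemma \ref{lem:general}, $K(\rho\phi)\simeq(K\rho)\phi+2ty\rho\, w^{(2)}$. Hence $Y=\rho\phi+2tw^{(3)}$ satisfies
\[\phi+KY\simeq(1+K\rho)\phi+2t\big(y\rho\, w^{(2)}+Kw^{(3)}\big)\simeq Y,\]
and Lemma \ref{lem:unfold} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CC}]
Compose Bijections \ref{bij:del}, \ref{bij:cs2} and \ref{bij:exch2}. Since $\phi\approx N\xi$, we obtain
\[W\approx2x+4tx\,\xi+4tN\xi+6t^2w^{(3)}+6t^2\xi\phi.\]
The term $2x$ corresponds to $n=0$. In the other terms, the weights give the numbers of edges and vertices, the cycles give the number of faces, and Euler's formula gives the genus. These terms are the four sets of the theorem. Finally, $6\binom{2n-1}{3}=2(2n-3)(n-1)(2n-1)$.
\end{proof}

\subsection{Generalized R\'emy bijection}

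Let $a$ be the class of pointed maps, and $a^{(1)}$ the class of pointed maps with one pin. Marked vertices have weight $1$. Theorem \ref{thm:remy} follows from the next equivalence by forgetting the slots.

\begin{bij}\label{bij:remy}
$\nu a\simeq1+t\big(2\xi+a^{(1)}+a\tr a\big)$.
\end{bij}
\begin{proof}
Put $K'A=KA+tyaA$ and $H=2\xi+a^{(1)}$. The root deletion used for Lemma \ref{lem:general} gives
\[a\simeq y+K'a,\qquad a^{(1)}\simeq ya+ty\big(2wa^{(1)}+2a\,a^{(1)}+2a\xi+\D a^{(1)}\big).\]
Adding $2\xi\simeq2yw+2K\xi$ to the second equivalence, we get
\begin{equation}\label{H}
H\simeq y(2w+a)+K'H+tya\,a^{(1)}.
\end{equation}
Moving the root to the chosen corner, and leaving a pin in its old place, shows that $\D\tr a\simeq a^{(1)}$. Let $Y=1+tH+ta\tr a$. By \eqref{R3} and \eqref{H},
\[K'Y\simeq ty(2w+a)+tK'H+t(K'a)\tr a+t^2ya\,a^{(1)}\simeq tH+t(K'a)\tr a.\]
Therefore $Y\simeq1+ty\tr a+K'Y$. On the other hand, \eqref{star} applied to $a\simeq y\,\nu a$ gives
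\[\nu a\simeq1+Sa+ta^2\simeq1+ty\tr a+K'\nu a.\]
By Lemma \ref{lem:unfold} for $K'$, the classes $Y$ and $\nu a$ are equivalent.
\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:rules}]
For \eqref{R1}, send $(a,b)$ to $(b,a)$. The two root words have the same length, and we match them in order. Slots lying in cycles are matched with themselves.

For \eqref{R2}, the chosen slot is either a slot of $A$, which gives the first term, or the additional first slot, which gives the second. For \eqref{R3}, it belongs either to $A$ or to $\tr B$.

In $\nabla(A^\bullet)$, the marked slot either differs from the slot $s$ chosen by $\nabla$ or equals it. This gives the first half of \eqref{R4}. In $(\D A)^\bullet$, the objects whose marked slot is $s''$ form a copy of $\D A$. The others form $\D(A^\bullet)$, a mark on $s'$ being read as a mark on $s$.

For \eqref{R5}, take $(a,s)\in\D A$ and let $r$ be the deleted slot. There are four cases.
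\begin{itemize}
\item If $r\notin\{s',s''\}$, then deleting $r$ commutes with applying $\D$ at $s$. These objects form $\D(A^-)$.
\item If $r=s'$, then $r$ is the last slot of the root word. These objects form $\nu\D A$.
\item If $r=s''$ and $s$ is the last slot of the root word of $a$, the net effect is to add an empty cycle. These objects form $NA$.
\item If $r=s''$ and $s$ is any other slot, then $(a,s)$ is also an object of $\D(\nu A)$. The two boundaries differ only in that one has lost $s''$ and the other has lost the last slot of the root word of $a$. In $\D A$ these two slots lie in the same list, namely $(s''V)$ or $Us''Vs'$. We match the two shortened lists in order.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:unfold}]
The first claim holds because $K$ distributes over sums. Since $K$ respects equivalences, $Y\simeq A+KY$ induces equivalences
\[K^kY\simeq K^kA+K^{k+1}Y\qquad(k\geq0).\]
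Given an object of $Y$, apply them for $k=0,1,\dots$ until the image lies in $K^kA$. This must happen, because the weight is preserved and all weights in $K^kY$ are divisible by $t^k$. Conversely, an object of $K^kA$ is brought back to $Y$ by the inverses of the equivalences with indices $k,k-1,\dots,0$. These two procedures are inverse to each other, and the bijections between slots are composed along the way.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cubic}]
Each back edge lowers the total cycle rank (edges minus vertices plus components) by one. A disconnecting step leaves it unchanged, and the final pieces have cycle rank $0$. An edge that ends at a leg cannot become a back edge later. So there are $n-v+1=2g+f-1$ distinct back edges.

A single edge ends at a leaf or at a leg, which gives $x+J$. For any other open map, the first step of the exploration is clearly reversible, and we only have to check the boundaries. The tour of the root face reaches $u$ and leaves it through $u_1$. A tour that arrives at $u$ through $u_1$ leaves through $u_2$, and one that arrives through $u_2$ returns to the root.

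In the disconnected case, the root words of the two components are therefore read one after the other, as in $m^2$. In the connected case, let $s$ be the leg $u_2$. If the root word of the smaller map is $UsV$, the tour reads $U$ and returns to the root, while $V$ closes up into a face. If the root word is $U$ and $s$ lies in a face $(sV)$, the tour reads $U$, passes from $u_1$ to $u_2$, reads $V$ and returns to the root. This is the definition of $\nabla$.

The formulas for $\xi$ and $m^{(3)}$ come from the same step, by distributing the marked leaves among the components. For $\xi$, the single edge with a marked leaf gives the term $1$.

An object of $\nabla\phi$ is an open map with a marked leaf and a chosen leg $s$. Its root word lists the other legs in the face of $s$, starting from $s$. Take $s$ as the new root and mark the old root vertex. This gives an object of $m^{(2)}$ with the same boundary. It remains to record whether the old root is the first or the second marked leaf reached by the exploration, which gives the factor $2$.
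\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:general}]
If the map is a bare vertex we get $xy$. Otherwise, let $h$ be the half-edge that precedes the root around the root vertex. The corner between $h$ and the root is the last slot of the root word, and it accounts for a factor $y$. If $h$ is a pin, remove it. Otherwise delete the edge containing $h$.

If this edge is a bridge, root the far component at the place where the edge was attached. The tour of the root face reads the root word of the near component, then that of the far one, and then the last corner.

If it is not a bridge, its other end was inserted in a corner $s$ of the remaining map, which it cut into $s'$ and $s''$. Any corner $s$ can occur. Before its last corner, the tour reads $Us'$ if the root word of the remaining map is $UsV$, and then $(s''V)$ is a face. It reads $Us''Vs'$ if the root word is $U$ and $s$ lies in a face $(sV)$. This is the definition of $\D$. Thus
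\[w^{(k)}\simeq y\Big(w^{(k-1)}+t\sum_{i+j=k}w^{(i)}w^{(j)}+t\D w^{(k)}\Big),\]
where $w^{(-1)}$ stands for $x$. The cases $k=0,1,3$ are the first three claims.

For the last claim, insert a new root in the chosen corner and turn the old root into a pin. We get a map with two pins and the required boundary. The factor $2$ records which pin was the root, the pins being ordered by the above decomposition (near component first).
\end{proof}

\section{Controlling the degrees of the faces}\label{sec:deg}

Among the three stages of Section \ref{sec:general}, only Bijection \ref{bij:cs2} forgets the face degrees. We can keep them if we add one term to each side. By duality, this is the same as controlling vertex degrees.

\begin{thm}\label{thm:deg}
With corners as slots, there is an equivalence
\begin{equation}\label{deg}
w^-+\nu w+3\nu^2\xi\simeq3\nu(w^\bullet)+(2x+3t\phi)(1+2t\xi)+tN\xi+6t^2w^{(3)}.
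\end{equation}
\end{thm}

\begin{proof}
By Lemma \ref{lem:general} and \eqref{R4}, $w^\bullet\simeq w+ty\D w+K(w^\bullet)$. Delete one slot from the root word and use \eqref{star}. This gives
\[\nu(w^\bullet)\simeq\nu w+t\D w+ty\tr(w^\bullet)+K\nu(w^\bullet).\]
Doing the same twice to $\xi\simeq yw+K\xi$ gives first $\nu\xi\simeq w+ty\phi+K\nu\xi$, and then
\[\nu^2\xi\simeq\nu w+t\phi+ty\tr(\nu\xi)+K\nu^2\xi.\]
We have $\tr(w^\bullet)\simeq\tr(\nu\xi)$. Indeed, turn the root into a pin and insert a new root in the marked corner; $\nu$ compensates for the splitting of that corner.

Put $E=\nu w+ty\tr(w^\bullet)$. Lemma \ref{lem:unfold} gives $\nu(w^\bullet)\simeq PE+tP\D w$ and $\nu^2\xi\simeq PE+tP\phi$. Hence
\[\nu^2\xi+tP\D w\simeq\nu(w^\bullet)+tP\phi.\]
Combine three copies of this equivalence with Bijections \ref{bij:del} and \ref{bij:exch2}.
\end{proof}

If the degrees are forgotten, $\nu^2\xi$ and $\nu(w^\bullet)$ both count maps with a marked corner, and we recover \eqref{CC}. So \eqref{deg} is a Carrell--Chapuy formula with degree control, whose existence was left as a question in \cite[Section 6]{Louf}.

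Let $F$ be the generating function of unrooted maps with at least one edge. A map is counted with the inverse of its number of automorphisms, a factor $x$ per vertex, and a factor $p_k$ per face of degree $k$. Put $\partial_k=k\,\partial/\partial p_k$, and write $F_k=\partial_kF$, $F_{k,l}=\partial_k\partial_lF$, and so on.

\begin{cor}\label{cor:KP}
For all $k\geq1$,
\[F_{3,k}+3F_{1,k+2}=3F_{2,k+1}+F_{1,1,1,k}+6F_{1,1}F_{1,k}.\]
The cases $k=1$ and $k=2$ are the first two equations of the KP hierarchy.
\end{cor}

\begin{proof}
Identify each class with its generating function. We set $t=1$, and give the weight $y^i$ to a root word of length $i$ and $p_i$ to a cycle of length $i$. Then $N=p_0$, the operation $\nu$ is division by $y$, and
\[w=xy+\sum_{k\geq1}y^{k+1}F_k.\]
For $j\in\{-1,0,1\}$, put $\ell_j=\sum_{i\geq1}p_{i+j}\partial_i$ and $L_j=y^{1+j}\,\partial/\partial y+\ell_j$. Then
\[w^-=L_{-1}w,\qquad w^\bullet=L_0w,\qquad\xi=L_1w,\qquad6w^{(3)}=L_1^3w.\]
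The coefficients of $y^2$, $y^3$ and $y^4$ in $w=y(x+w^2+\D w)$ give
\[\ell_1F=F_1-xp_1,\qquad\ell_0F=F_2-x^2,\qquad\ell_{-1}F=F_3+(p_0-2x)F_1.\]
The commutator $\partial_k\ell_j-\ell_j\partial_k$ equals $k\partial_{k-j}$ if $k>j$, and vanishes for $k=j=1$. It follows that, for $k\geq1$,
\begin{gather*}
[y^{k+1}]\,\xi=F_{1,k},\qquad[y^{k+1}]\,w^\bullet=F_{2,k}+F_k,\\
[y^{k+1}]\,w^-=F_{3,k}+(p_0-2x)F_{1,k}+2F_{k+1}.
\end{gather*}
In particular $L_1w=\partial_1w$. Since $L_1$ commutes with $\partial_1$, we get $6w^{(3)}=\partial_1^3w$. Also $\phi=\ell_1F_1=F_{1,1}-x$. The coefficient of $y^{k+1}$ in \eqref{deg} now reads
\begin{multline*}
F_{3,k}+(p_0-2x)F_{1,k}+3F_{k+1}+3F_{1,k+2}\\
=3F_{2,k+1}+3F_{k+1}+(6F_{1,1}-2x+p_0)F_{1,k}+F_{1,1,1,k},
\end{multline*}
which is the claim.
\end{proof}

\section{The proof of the cut-and-slide formula in any genus}\label{sec:calc}

We now derive Corollary \ref{cor:cs}. This step is a calculation, and we do not have a direct bijection for \eqref{cs}. In this section $N$ and $z$ are variables, a prime denotes $-d/dz$, and
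\[w=\sum_{g,n,f}Q_g(n,f)\,x^{n+2-2g-f}N^{f-1}z^{-2n-1},\qquad\xi=w',\qquad a=w|_{x\to x+1}-w.\]
The series $a$ counts pointed maps. Theorems \ref{thm:CC} and \ref{thm:remy}, together with their trivial cases $n=0$, say that
\begin{align}
z^2\xi+zw&=2x+4(x+N)\xi+6N\xi^2+\xi'',\label{ode1}\\
za&=1+2\xi+a'+Na^2.\label{ode2}
\end{align}
Subtracting \eqref{ode1} from the same equation at $x+1$ gives
\begin{equation}\label{ode3}
z^2a'+za=2+4\xi+4(x+1+N)a'+6N(2\xi a'+a'^2)+a'''.
\end{equation}
Put $s=z-2Na$. Differentiating \eqref{ode2} twice, with $z'=-1$, we find $a''=sa'-a-2\xi'$ and then
\[a'''=(s^2-2)a'-2Na'^2-sa-2s\xi'-2\xi''.\]
Equation \eqref{ode2} also gives
\[(s+z)a=2(1+2\xi+a'),\qquad s^2-z^2=-4N(1+2\xi+a').\]
After these substitutions, \eqref{ode3} reduces to $2(x+N\xi)a'=s\xi'+\xi''$. This can be written
\[\big(2(x+N\xi)a\big)'=(z\xi+w+\xi')'.\]
Neither series has a constant term in $z$, so
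\[2(x+N\xi)\,a=z\xi+w+\xi'.\]

Extract the coefficient of $x^vN^{f-1}z^{-2n-1}$, where $v=n+2-2g-f$. On the right, $z\xi+w$ contributes $2(n+1)Q_g(n,f)$, and $\xi'$ contributes nothing because of the parity in Euler's formula. On the left, the same parity forces the number of marked vertices to be odd, say $2k+1$. The term $xa$ then gives $\binom{v+2k}{2k+1}Q_{g-k}(n,f)$ for each $k\geq0$, and the term $N\xi a$ gives the second sum in \eqref{cs}. The summand with $k=0$ of the first sum is $vQ_g(n,f)$. Moving it to the other side proves \eqref{cs}, since $n+1-v=2g+f-1$.\qed

\section{Random generation}\label{sec:sample}

\begin{cor}
A uniform rooted triangulation with $3n$ edges and genus $g$, when one exists, can be generated in expected time polynomial in $n$, uniformly in $g$. The same holds for rooted maps with prescribed numbers of edges and faces and prescribed genus.
\end{cor}

\begin{proof}
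Each of our bijections is composed of a bounded number of applications of Lemma \ref{lem:unfold}. On a map with $O(n)$ edges, each application makes $O(n)$ steps. A step deletes or restores roots, compares two marks and renames slots. So the bijections and their inverses take polynomial time.

Tabulate the numbers $T(i,h)$ for $i\leq n$ using \eqref{GJ}; they have $O(n\log n)$ digits. Choose a summand on the right of \eqref{GJ} with probability proportional to its value. Generate the corresponding smaller maps recursively, and graft leaves on them uniformly at random, as in the proof of Corollary \ref{cor:GJ}. Then apply the inverse of the bijection of Theorem \ref{thm:precubic} and forget the marked edge. The result is uniform, because every map has exactly $n+1$ back edges. There are $O(n)$ recursive calls in total. For general maps, use Theorem \ref{thm:CC} in the same way.
\end{proof}

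\end{document}
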